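\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathbb F}
\newcommand{\PG}{\mathrm{PG}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fy}{\mathfrak y}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hgt}{ht}
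\DeclareMathOperator{\Frac}{Frac}

\title{The No-Four-in-Line Problem in Finite Planes of Arbitrary Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The no-four-in-line problem in a finite plane asks for the largest size $m_3(2,q)$ of a subset of $\PG(2,q)$ without four collinear points. Counting gives $m_3(2,q)\le 2q+3$, and Thas proved the bound $2q+1$ for $q>3$ in 1975. Blokhuis offered a prize for replacing the coefficient $2$ by a smaller constant.

We prove that there is an absolute constant $\varepsilon>0$ such that $m_3(2,q)\le(2-\varepsilon)q$ for every sufficiently large prime power $q$. One constant serves all characteristics, including $2$ and $3$. The proof derives differential equations from a nearly extremal set. It uses compactness and gives no numerical value for $\varepsilon$.
\end{abstract}

\maketitle

\section{Introduction}

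A planar point set is called \emph{no-$(k+1)$-in-line} if every line contains at most $k$ of its points. Dudeney's no-three-in-line problem asks for the largest such set in the $n\times n$ grid when $k=2$. For every $k$, the rows give the upper bound $kn$. Kov\'acs, Nagy and Szab\'o \cite{KNS} came within $3n$ of this bound for fixed $k$ and large $n$. Grebennikov and Kwan \cite{GK} attained it for very large $k$, and Ghosal et al.\ \cite{G6} attained it for all $k\ge3$ and large $n$. For $k=2$, the lower bound $(1.5-o(1))n$ of Hall, Jackson, Sudbery and Wild \cite{HJSW} was only recently improved by Prellberg \cite{Pre}.

The constructions in \cite{HJSW,KNS} come from conics over finite fields. In a finite plane the problem is much less understood, and \cite{KNS} singles out the case $k=3$. That case is our subject.

\begin{definition}
Let $m_k(2,q)$ be the largest size of a no-$(k+1)$-in-line set in $\PG(2,q)$.
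\end{definition}

The lines through one point of the set give Barlotti's bound $m_k(2,q)\le(k-1)q+k$ \cite{Bar}. For $1<k<q$, equality holds when $k$ and $q$ are powers of $2$ \cite{Den}, and it never holds for odd $q$ \cite{BBM}. For $k=3$, the classical result is the following.

\begin{theorem}[Thas \cite{Thas}]
If $q>3$, then $m_3(2,q)\le 2q+1$.
\end{theorem}

The later bounds for general $k$, such as those of Ball \cite{Ball} and Weiner \cite{Wei}, keep the leading term $(k-1)q$; see \cite{AZ,BH} for surveys. Cubic curves give about $q+2\sqrt q$ points with no four collinear. Ball and Hirschfeld \cite{BH} record a prize offered by Blokhuis for progress on either side: a construction with $cq$ points for some $c>1$, or an upper bound $cq$ with $c<2$ for all large $q$. Our main result is such an upper bound.

\begin{theorem}\label{main}
There are absolute constants $\varepsilon>0$ and $q_0$ such that, for every prime power $q\ge q_0$,
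\[ m_3(2,q)\le(2-\varepsilon)q. \]
\end{theorem}

The analogous statement is false for $k=2$, because of conics, and for $k=4$, by \cite{Den}. Theorem \ref{main} also improves the bound $2q+k-2$ on the length of almost MDS codes (see \cite{AZ}).

\begin{corollary}
For large $q$ and every $k\ge3$, a linear $[n,k,n-k]_q$ code has $n\le(2-\varepsilon)q+k-3$.
\end{corollary}

\begin{proof}
Shortening gives a three-dimensional code of length $n-k+3$ with at most three columns on each line. If a column is zero, or two columns are proportional, this length is at most $q+3$. Otherwise Theorem \ref{main} applies.
\end{proof}

Several ideas below have earlier sources. Differential equations were used against maximal arcs by Ball, Blokhuis and Mazzocca \cite{BBM}. Our vector field $\cF$ underlies the theory of St\"ohr and Voloch \cite{SV}. The dimension count in Lemma \ref{rank} imitates the Cayley--Bacharach argument for instability of vector bundles. Section \ref{sec:sep} uses Stepanov's method \cite{Ste}, and its passage from a linear differential equation to an algebraic function is in the spirit of Harris and Sibuya \cite{HS}. Lemma \ref{segre}(a) is a form of Segre's lemma of tangents \cite{Seg}.

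\medskip\noindent\textbf{Outline of the paper.}
In Section \ref{sec:pre} we assume that Theorem \ref{main} fails and set up the asymptotic notation. Section \ref{sec:large} obtains a contradiction when the characteristic tends to infinity; the proof of its key proposition occupies Section \ref{sec:sep}. Section \ref{sec:fixed} treats a fixed characteristic $p$, with separate arguments for $p\ge5$, $p=2$ and $p=3$. We close with open problems in Section \ref{sec:end}.

\section{Preliminaries}\label{sec:pre}

\subsection{Lines and triple points}

Suppose that Theorem \ref{main} is false. By duality, there is a sequence $q\to\infty$ with sets $\cL$ of $(2-o(1))q$ lines in $\PG(2,q)$, no four of them concurrent. Fix a non-principal ultrafilter on this sequence. All objects are sequences indexed by $q$, statements are required for a set of $q$ in the ultrafilter, and limits are taken along it. In particular, the characteristic $p$ is either fixed or tends to infinity.

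Choose the line at infinity outside $\cL$. Let $X(z)$ be the number of lines of $\cL$ through $z$, and put
\[ Y=\{z\in\F_q^2:X(z)=3\},\qquad Z=\{z\in\F_q^2:X(z)=0\}. \]
The \emph{density} of $A\subseteq\F_q^2$ is $\lim|A|/q^2$, and \emph{a.e.}\ means outside a set of density zero. For $L\in\cL$, summing over the projective points of $L$ gives $\sum_{z\in L}(3-X(z))=2q+3-|\cL|=o(q)$. Double counting now yields the first part of the next observation.

\begin{observation}\label{obs}
\begin{enumerate}[label=(\alph*)]
\item Each line of $\cL$ has $q-o(q)$ points in $Y$. The sets $Y$ and $Z$ have densities $2/3$ and $1/3$.
\item There is no $\cL_0\subseteq\cL$ such that a.e.\ point of $Y$ lies on exactly one line of $\cL_0$.
\end{enumerate}
\end{observation}

For (b), such a set would have $(2/3+o(1))q$ lines. By (a), almost all pairs of them would meet in $Y$, and each point accounts for at most three pairs.

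\subsection{Polynomials of degree $O(q)$}

The degree of $f\in\F_q(u,v)$ is the larger of the degrees of its numerator and denominator in lowest terms. Let $\cK$ be the field of sequences $f$ with finite \emph{height} $\hgt f=\lim\deg f/q$, and let $K$ be the subfield of height zero. Let $R_s\subset\cK$ consist of the quotients of a polynomial of degree at most $(s+o(1))q$ by a polynomial of degree $o(q)$, and put $R=\bigcup_sR_s$.

Thus $R_0=K$, $R_s=0$ for $s<0$, and $R_sR_t\subseteq R_{s+t}$. Each $R_s$ is a $K$-space stable under $\partial_1=\partial/\partial u$ and $\partial_2=\partial/\partial v$. By Gauss's lemma, $K$ is algebraically closed in $\cK$, and $R$ is integrally closed in $\cK$.

Write $\ord_zf$ for the multiplicity at $z$ of the numerator minus that of the denominator. Write $f\equiv_zg$ if $\ord_z(f-g)>0$. A nonzero element of $K$ has order $0$ a.e. Conversely, by interpolation, each set of density zero lies on a curve of degree $o(q)$. Define
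\[ U=u^q-u,\qquad V=v^q-v,\qquad \cF=U\partial_1+V\partial_2,\qquad G=\prod_{L\in\cL}L\in R_2, \]
where lines are identified with linear polynomials over $\F_q$. At a point $z\in\F_q^2$, the vector field $\cF$ agrees with minus the Euler field up to terms of order $q$. Hence
\begin{equation}\label{euler}
\cF f/f\equiv_z-\ord_zf .
\end{equation}
We say that $f$ \emph{vanishes on $\cL$} if it vanishes identically on all but $o(q)$ lines of $\cL$.

\begin{lemma}\label{basic}
The elements $U,V$ are algebraically independent over $K$. Let $f\in R_s$.
\begin{enumerate}[label=(\alph*)]
\item Suppose that $f\ne0$, that $\ord_zf\ge i$ a.e., and that $\ord_zf\ge i+j$ a.e.\ on a set of density $\theta$. Then $i+j\theta\le s$.
\item If $\ord_zf\ge j$ a.e., then $f$ is a form of degree $j$ in $U,V$ with coefficients in $R_{s-j}$. The coefficients are unique if $s<j+1$.
\item If $V^if\in U^jR$, then $f\in U^jR_{s-j}$. The same holds with $U$ and $V$ exchanged.
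\item If $f$ vanishes on $\cL$, then $f\in GR_{s-2}$. This is the case if $\ord_zf\ge j>s$ a.e.\ on $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
A nonzero polynomial $f$ satisfies $\sum_z\ord_zf\le q\deg f$ \cite{DKSS}, which gives (a). Every polynomial is uniquely a sum $\sum c_{ab}U^aV^b$, where $c_{ab}$ has degree less than $q$ in each variable, and then $\deg c_{ab}\le\deg f-(a+b)q$. It has order at least $j$ everywhere exactly when $c_{ab}=0$ for $a+b<j$. This gives the independence. It also gives (b), after multiplication by a polynomial of degree $o(q)$ that vanishes to order $j$ at the exceptional points. Parts (c) and (d) follow from unique factorisation and Observation \ref{obs}(a).
\end{proof}

\subsection{Curves through $Y$ and through $Z$}\label{sec:conn}

Let $\sigma$ be the limit of $d/q$, where $d$ is the least degree of a curve containing $Z$. Interpolation gives $\sigma\le\sqrt{2/3}<1$. Put
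\[ M=\{g\in R_1:g=0\text{ a.e.\ on }Y\},\qquad N=\{\phi\in R_\sigma:\phi=0\text{ a.e.\ on }Z\}\ne0. \]
For $s<\sigma$, no nonzero element of $R_s$ vanishes a.e.\ on $Z$. Since $\cF L=L^q-L$, the quotient $\cF G/G=\sum_L(L^{q-1}-1)$ lies in $R_1$ and takes the value $-X(z)$ at $z$.

In the rest of this subsection $p\ne3$. Define $w$ by
\begin{equation}\label{wdef}
\cF G=3(w-1)G.
\end{equation}
Then $w\in M$, and $w=1$ on $Z$. For $g\in M$ and $\phi\in N$, Lemma \ref{basic}(b) gives
\[ g\phi=U\lambda_{g,1}(\phi)+V\lambda_{g,2}(\phi),\qquad (1-w)g=UB_1+VB_2. \]
Here $B_a\in R_1$, and the $K$-linear maps $\lambda_{g,a}\colon N\to R_\sigma$ are unique. Put
\[ A_a=\lambda_{w,a},\qquad \nabla_a\phi=\partial_a\phi+A_a(\phi),\qquad \nabla_ag=\partial_ag+B_a, \]
using some choice of the $B_a$. Differentiating the identity for $w\phi$ at the points of $Z$ shows that $\nabla_a\phi\in N$. Differentiating the identity for $(1-w)g$ at the points of $Y$ shows that $\nabla_ag\in M$. On $N$, the operators $\nabla_a$ satisfy the Leibniz rule over $K$. By construction,
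\begin{equation}\label{conn}
\cF\phi+w\phi=U\nabla_1\phi+V\nabla_2\phi,\qquad \cF g+(1-w)g=U\nabla_1g+V\nabla_2g.
\end{equation}
By Lemma \ref{basic}(c), there is an alternating form $\omega\colon N\times N\to R_{2\sigma-1}$ with
\begin{equation}\label{omega}
\phi A_2(\phi')-\phi'A_2(\phi)=U\omega(\phi,\phi'),\qquad \phi A_1(\phi')-\phi'A_1(\phi)=-V\omega(\phi,\phi').
\end{equation}

\begin{lemma}\label{line}
If $\omega$ vanishes identically on a nonzero subspace $N'\subseteq N$, then $\dim_KN'=1$.
\end{lemma}

\begin{proof}
The quotients $\alpha_a=A_a(\phi)/\phi$ do not depend on $\phi\in N'\setminus\{0\}$. Let $\phi_0$ be their least common denominator. Since $w=U\alpha_1+V\alpha_2$, the polynomial $\phi_0$ vanishes on $Z$, so $\hgt\phi_0\ge\sigma$. Each $\phi\in N'$ has $\phi\alpha_a\in R$, and therefore $\phi/\phi_0\in R_0=K$.
\end{proof}

\section{The upper bound in large characteristic}\label{sec:large}

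In this section and the next, $p\to\infty$, so $\cK$ has characteristic zero. Put
\[ m=V/U,\qquad F=K(m),\qquad \delta=\cF/U=\partial_1+m\partial_2. \]
Then $\delta U=-1$, $\delta m=0$ and $\delta F\subseteq F$. A nonzero element of $F$ has order $0$ a.e.

\begin{definition}
A \emph{system} $(W,\mu)$ consists of an element $\mu\in\cK$ and a finite-dimensional $F$-subspace $W\subset\cK$ with $(\delta+\mu)W\subseteq W$. It is \emph{separating} if some quotient $\rho$ of two nonzero elements of $W$ has $\ord_z\rho>0$ a.e.\ on $Z$ and $\ord_z\rho\le0$ a.e.\ on $Y$.
\end{definition}

The next two propositions contradict each other, so they exclude the case $p\to\infty$.

\begin{proposition}\label{exists}
There is a separating system.
\end{proposition}

\begin{proposition}\label{none}
There is no separating system.
\end{proposition}

We postpone Proposition \ref{none} to Section \ref{sec:sep}. For Proposition \ref{exists}, let $\cE$ be the $\cK$-span of the maps $\lambda_{g,a}$ in $\operatorname{Hom}_K(N,\cK)$, and let $r=\dim_\cK\cE$. The inclusion $\iota\colon N\to\cK$ equals $\lambda_{U,1}=\lambda_{V,2}$, and $g\iota=U\lambda_{g,1}+V\lambda_{g,2}$. So for either fixed $a$, the maps $\lambda_{g,a}$ span $\cE$. Put $D_a\lambda=\partial_a\circ\lambda-\lambda\circ\nabla_a$.

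\begin{lemma}[Rank bound]\label{rank}
The space $\cE$ is stable under $D_1$ and $D_2$, and $r\le3$. If $r=3$, then $\dim_KM<\infty$.
\end{lemma}

\begin{proof}
By \eqref{conn},
\[ (\cF+1)(g\phi)=U(\phi\nabla_1g+g\nabla_1\phi)+V(\phi\nabla_2g+g\nabla_2\phi). \]
Both sides are quadratic forms in $U,V$ over $R_\sigma$. Comparing the coefficients of $U^2$ and $V^2$ gives $D_a\lambda_{g,a}=\lambda_{\nabla_ag,a}$. This proves stability.

Suppose that $\iota,\lambda_{g_1,2},\dots,\lambda_{g_j,2}$ are independent, and let $0<\eta<1-\sigma$. We claim that $\sum c_ig_i$, with $c_i\in R_\eta$, vanishes a.e.\ only if all $c_i$ are zero. Indeed, if it vanishes a.e., it equals $aU+bV$ with $a,b\in R_\eta$. Multiply by $\phi\in N$. Uniqueness in Lemma \ref{basic}(b) gives $\sum c_i\lambda_{g_i,2}=b\iota$, which proves the claim.

After scaling, the $g_i$ are polynomials that vanish at all points outside $Z$. Taking polynomials $c_i$ of degree at most $\eta q$, we obtain a space of functions on $Z$ of dimension $(j\eta^2/2+o(1))q^2$. For $s<\sigma$, the polynomials of degree at most $sq$ embed in the functions on $Z$. These two spaces are orthogonal, because a polynomial of degree less than $2(q-1)$ has sum zero over $\F_q^2$. Letting $s\to\sigma$ and $\eta\to1-\sigma$ gives
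\[ \sigma^2+j(1-\sigma)^2\le 2/3. \]
The left side is at least $j/(j+1)$, with equality only at $\sigma=j/(j+1)$. Hence $r\le3$, and $r=3$ forces $\sigma=2/3$.

Let $r=3$. Any matrix $(V\lambda_{g_i,2}(\phi_j))$ has rank at most one modulo $U$. So every $3\times3$ determinant $\det(\lambda_{g_i,2}(\phi_j))$ lies in $U^2R_{3\sigma-2}=U^2K$. By Cramer's rule, the maps $\lambda_{g,2}$ span a three-dimensional $K$-space. The same holds for the $\lambda_{g,1}$, and $g\mapsto(\lambda_{g,1},\lambda_{g,2})$ is injective.
\end{proof}

The next lemma distinguishes $Y$ from $Z$ by the three distinct tangents of $G$ at a point of $Y$.

\begin{lemma}\label{suff}
Let $\kappa_1,\kappa_2\in\cK$ satisfy $\partial_1\kappa_2-\partial_2\kappa_1\in K$, and let $\Psi\subseteq R$ be a nonzero $K$-space stable under both operators $\partial_a-\kappa_a$. Put $\eta_a=\kappa_a+\frac23\partial_aG/G$ and $\mu=\eta_1+m\eta_2$. If there is a system $(W,\mu)$ with $1\in W$, then there is a separating system.
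\end{lemma}

\begin{proof}
Let $\partial_*=U\partial_2$ and $\mathcal D=\partial_*+U\eta_2$. Direct calculation gives $\partial_*U=0$, $\partial_*m=-1$, $\partial_*F\subseteq F+UF$ and
\[ [\delta+\mu,\mathcal D]=U(\partial_1\kappa_2-\partial_2\kappa_1)\in UK. \]
So if $(W,\mu)$ is a system, then $(W+UW+\mathcal DW,\mu)$ is one too. Let $l=\dim_FW$. After $l$ such steps we have a system containing $1$ and $\rho=\mathcal D^l1$. We show that $\rho$ separates.

Fix $0\ne\psi_0\in\Psi$ and an integer $n$, and consider a point $z$ with $\ord_z\psi_0<n$. Apply the operators $\partial_a-\kappa_a$ for as long as one of them lowers the order at $z$. For a.e.\ such $z$ this stops in fewer than $n$ steps. It stops at an element $\psi$, from a fixed finite set, with
\[ i:=\ord_z\psi<n,\qquad \ord_z(\kappa_a-\partial_a\psi/\psi)\ge0\quad(a=1,2). \]
By \eqref{euler}, $U\mu\equiv_z-j$, where $j=i+\frac23X(z)$ is an integer. Hence $(\delta+\mu)^t1$ has order $-t$ for $0\le t\le j$. The elements with $0\le t\le l$ satisfy a fixed nontrivial linear relation over $F$, so $i\le j<l$ a.e.

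The residue field of $\ord_z$ is $\F_q(m)$, and $\partial_*$ induces $-d/dm$ on it. Let $\bar\psi$ and $\bar G$ be the residues of $\psi/U^i$ and $G/U^{X(z)}$. They are polynomials in $m$, and $\deg\bar\psi<l$. The residue of $\rho$ is
\[ (-1)^l\,\frac{(\bar\psi\,\bar G^{2/3})^{(l)}}{\bar\psi\,\bar G^{2/3}}, \]
with the derivative expanded formally. If $z\in Z$, then $\bar G$ is constant and this residue is zero. If $z\in Y$, then $\bar G$ has a simple root. If $\bar\psi$ has order $i'$ at that root, the leading polar coefficient is $\pm\prod_{t<l}(i'+\frac23-t)$, which is nonzero for large $p$.

By Lemma \ref{basic}(a), the omitted points have density $O(1/n)$. As $\rho$ does not depend on $n$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{exists}]
We distinguish three cases.

\smallskip\noindent\textbf{Case 1: $r=3$.}
By Lemma \ref{rank} and \eqref{conn}, the $F$-span of $M$ is a system with $\mu=(1-w)/U$. The quotient $U/w$ separates.

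\smallskip\noindent\textbf{Case 2: some line $K\phi\subseteq N$ is stable under both $\nabla_a$.}
Write $\nabla_a\phi=\beta_a\phi$. Take $\Psi=K\phi^2$ and $\kappa_a=2\partial_a\phi/\phi$. By \eqref{wdef} and \eqref{conn}, the element $\mu$ of Lemma \ref{suff} is $-2/U+2(\beta_1+m\beta_2)$. The lemma applies with $W=F+FU^{-1}+FU^{-2}$.

\smallskip\noindent\textbf{Case 3: neither of the above.}
By Lemma \ref{line}, $\omega$ is nonzero on every nonzero $\nabla$-stable subspace of $N$. In particular $r=2$. The space $N$ embeds in the dual $\cE^*$ and spans it. The $\nabla_a$ extend to the connection on $\cE^*$ dual to $D_a$.

Let $\mathfrak A$ be the $K$-algebra of $\cK$-linear endomorphisms $E$ of $\cE^*$ with $EN\subseteq N$. It contains $\Theta=[\nabla_1,\nabla_2]$, and it is closed under $E\mapsto E_a=[\nabla_a,E]$. We claim that $\dim_K\mathfrak A\le4$.

If $\omega(\phi,\phi')\ne0$, then $(\det E)^j=\omega(E^j\phi,E^j\phi')/\omega(\phi,\phi')$ has height bounded independently of $j$. Thus $\det E\in K$, and $\tr E=\det(1+E)-1-\det E\in K$. Let $\mathfrak J$ be the radical of the form $\tr(EE')$ on $\mathfrak A$. It is closed under $E\mapsto E_a$. It spans a totally isotropic space of traceless $2\times2$ matrices, so its elements are multiples of one nilpotent matrix. The span of $\mathfrak JN$ is therefore $\nabla$-stable and lies in a line of $\cE^*$, so $\omega$ vanishes on it. Hence $\mathfrak J=0$. Pairing with elements of $\mathfrak A$ that form a basis of $\cK\mathfrak A$ now proves the claim.

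In $\bigwedge^2\cE$, equation \eqref{omega} and $w\iota=UA_1+VA_2$ give
\[ \iota\wedge A_2=U\omega,\qquad\iota\wedge A_1=-V\omega,\qquad A_1\wedge A_2=w\omega. \]
Define $\kappa_a$ and $Q(E)$ by $D_a\omega=\kappa_a\omega$ and $\iota\wedge(\iota E)=Q(E)\omega$. The $K$-span $\Psi$ of $\omega(N,N)$ is stable under $\partial_a-\kappa_a$. Moreover $\partial_1\kappa_2-\partial_2\kappa_1=-\tr\Theta\in K$.

We have $D_a\iota=-A_a$ and $[D_1,D_2]\iota=-\iota\Theta$. Evaluating $D_2(\iota\wedge A_1)-D_1(\iota\wedge A_2)$ in two ways gives
\[ U\kappa_1+V\kappa_2=2-2w+Q(\Theta). \]
So the element $\mu$ of Lemma \ref{suff} is $Q(\Theta)/U$. Next apply $UD_1+VD_2$, which sends $\iota$ to $-w\iota$, to the definition of $Q(E)$. We obtain
\[ \cF Q(E)+(2+Q(\Theta))Q(E)=UQ(E_1)+VQ(E_2). \]
Equivalently, $(\delta+\mu)(Q(E)/U^2)=(Q(E_1)+mQ(E_2))/U^2$. Hence the elements $1$, $Q(E)/U$ and $Q(E)/U^2$, for $E\in\mathfrak A$, span a system over $F$. Lemma \ref{suff} finishes the proof.
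\end{proof}

\section{Separating systems: proof of Proposition \ref{none}}\label{sec:sep}

Suppose that $(W,\mu)$ is separating. We first construct a finite cover of the plane, and show that $Y$ and $Z$ correspond to a partition of one of its fibres. We then translate the lines of $\cL$ into curves on the cover, and prove that such curves cannot exist.

Replacing $(W,\mu)$ by $(fW,\mu-\delta f/f)$, we may assume that $W$ has a basis $f_1,\dots,f_l\in R_b$ for some $b$. We use the following inequality twice. If $f\neq0$ is an $F$-linear combination of elements of $R_s$, and $\ord_zf\ge J$ a.e.\ on a set of density $\theta$, then
\begin{equation}\label{sz}
J\theta\le s.
\end{equation}
To see this, scale the coefficients so that they lie in $K[m]$ and have degree at most $i$. Then apply Lemma \ref{basic}(a) to $U^if\in R_{s+i}$.

\subsection{Step 1: A cover of the plane}

Let $\Lambda$ be the field generated over $K(U,V)$ by the quotients $f_i/f_j$. Let $\Lambda_0$ be the algebraic closure of $K(U,V)$ in $\Lambda$, and let $n<\infty$ be its degree. Let $\Sigma\to\mathbb P^2_K$ be the normalisation, in $\Lambda_0$, of the plane with affine coordinates $U,V$. It is geometrically irreducible, since $K$ is algebraically closed in $\cK$.

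Let $\cO$ be the integral closure of $K[U,V]$ in $\Lambda_0$. Then $\cO\subseteq R$. Writing down the integral equation also shows that the sections of $\cO_\Sigma(e)$ lie in $R_e$.

The derivations $\partial_a$ preserve $\Lambda_0$ and $K[U,V]$. By Seidenberg's theorem \cite{Sei}, a derivation of a Noetherian domain containing $\mathbb Q$ preserves its integral closure. So the $\partial_a$ preserve $\cO$.

Let $K_0\subset K$ be their common kernel. Use the coordinates $u^q=u+U$ and $v^q=v+V$, which are killed by the $\partial_a$. Let $\pi$ be an irreducible equation of an affine branch component, with one coefficient equal to $1$. Then $\pi$ vanishes at least twice along some prime divisor of $\cO$, so $\partial_a\pi$ also vanishes there. Thus $\pi$ divides $\partial_a\pi$, and $\partial_a\pi=0$.

The branch curve is therefore defined over $K_0$. In characteristic zero, the finite \'etale covers of a variety do not change under an extension of algebraically closed fields. So the cover is defined over $\overline{K_0}$. The point $o=\{U=V=0\}$ has coordinates $(u,v)$. These are algebraically independent over $K_0$, since a relation of least degree could be differentiated. Hence \emph{$o$ is a generic point with respect to the cover}.

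It follows that $\cO/(U,V)$ is a product of fields $K(\fy)$, indexed by the closed points $\fy$ above $o$, with total degree $n$. Lift its primitive idempotents to $\theta_\fy\in\cO$. The sets $A_\fy=\{z:\theta_\fy(z)=1\}$ partition $\F_q^2$ up to density zero.

Let $C=\cO\otimes_{K[U,V]}F[U]_{(U)}$. This is a $\delta$-stable Dedekind domain with $C/UC=\prod_\fy K(\fy)(m)$. Its elements have nonnegative order a.e. The elements of the prime $\fp$ corresponding to $\fy$ have positive order a.e.\ on $A_\fy$.

\begin{lemma}\label{dens}
The density of $A_\fy$ is $\deg\fy/n$.
\end{lemma}

\begin{proof}
Take a basis of $\Lambda_0$ over $K(U,V)$ in $\cO$. Its multiples by $1,U,\dots,U^{e-1}$ span an $F$-space of dimension $ne$. This space meets $\fp^J$ nontrivially whenever $J\deg\fy<ne$. Apply \eqref{sz} and let $e\to\infty$. The density is at most $\deg\fy/n$, and these upper bounds add up to $1$.
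\end{proof}

\subsection{Step 2: Orders of vanishing}

\begin{lemma}\label{const}
If $\rho$ is a quotient of two nonzero elements of $W$, then $\ord_z\rho$ is a.e.\ constant on each $A_\fy$.
\end{lemma}

\begin{proof}
Let $\zeta$ be an indeterminate, and extend $\delta$ by $\delta\zeta=\mu\zeta$. The graded ring $B=C[W\zeta]$ is $\delta$-stable. Fix $\fy$ and its prime $\fp$.

We first show that $\fp B$ is prime. Let $\hat C$ be the $\fp$-adic completion and put $\hat B=B\otimes_C\hat C$. This is a domain, because $\Lambda_0$ is algebraically closed in $\Frac B=\Lambda(f_1\zeta)$ and the characteristic is zero. The series $x\mapsto\sum_jU^j\delta^jx/j!$ converges in each degree and defines a ring endomorphism of $\hat B$. It kills $U$ and is the identity modulo $U$. So it embeds $B/\fp B=\hat B/U\hat B$ in $\hat B$, as required.

Put $a(z)=\min_i\ord_zf_i$ and $\nu_z(f\zeta^d)=\ord_zf-d\,a(z)$. Each homogeneous element of $B$ has $\nu_z\ge0$ a.e. Since $(\delta+\mu)f_i\in W$, equation \eqref{euler} gives $U\mu\equiv_za(z)$ a.e. Therefore $U\delta x/x\equiv_z-\nu_z(x)$ for homogeneous $x\neq0$. Thus $\delta$ lowers any bounded positive value of $\nu_z$ by exactly one.

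We claim that every $x\in B_{d_0}\setminus\fp B$ has $\nu_z(x)=0$ a.e.\ on $A_\fy$. Suppose instead that $\nu_z(x)>0$ on a set $A\subseteq A_\fy$ of density $\theta>0$. Put $I=\fp B+xB$, and let $h(d)$ be the rank of $B_d$ over $C$. This is the Hilbert function of the graded domain $B/\fp B$, so it is eventually a polynomial. For some constant $c$ and all large $d$,
\[ \dim_FB_d/I_d\le n\bigl(h(d)-h(d-d_0)\bigr)\le c\,h(d)/d. \]
The $F$-space $\sum_{j<d}U^jW^d\zeta^d$ has dimension at least $d\,h(d)$. Impose successively on its elements $x'$ the conditions $\delta^jx'\in I$ for $0\le j<J$. By the Leibniz rule, each condition is $F$-linear on the solutions of the previous ones. So a nonzero solution exists for $J=\lceil d^2/c\rceil-1$. By the preceding paragraph, it has $\nu_z(x')\ge J$ a.e.\ on $A$. Now \eqref{sz} gives $J\theta\le(b+1)d$, which is false for large $d$.

Finally, let $x\ne0$ be homogeneous, and let $j$ be maximal with $x\in\fp^jB$. Then $(\theta_\fy/U)^jx\in B\setminus\fp B$, so $\nu_z(x)=j$ a.e.\ on $A_\fy$. Apply this to the numerator and denominator of $\rho$, each multiplied by $\zeta$.
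\end{proof}

As the system is separating, each $A_\fy$ lies a.e.\ in $Y$ or a.e.\ in $Z$. This partitions the $n$ geometric points above $o$ into two sets $Y_0$ and $Z_0$. By Lemma \ref{dens},
\begin{equation}\label{third}
|Z_0|=n/3.
\end{equation}

\subsection{Step 3: Three lines for each point of $Y_0$}

Call a line through $o$ \emph{good for $y\in Y_0$} if the component of its preimage through $y$ contains no point of $Z_0$.

\begin{lemma}\label{good}
Every point of $Y_0$ has at least three good lines.
\end{lemma}

\begin{proof}
Work over $\overline K$, resolve the singularities of $\Sigma$, and blow up $Y_0$. Let $H$ be the pullback of a line, and let $E=\sum_{y\in Y_0}E_y$ be the exceptional divisor. If $Z_0$ is also blown up, then $H-E$ becomes a fibre of the pencil through $o$ plus the new exceptional curves. Hence $H-E$ is nef, and $(H-E)^2=|Z_0|>0$. A curve of $(H-E)$-degree zero can meet $E_y$ only in the direction of a good line.

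Nakamaye's theorem \cite[Theorem 10.3.5]{Laz} states that the augmented base locus of a big and nef divisor is its null locus. So there are integers $J>e$ such that the base points of $|eH-JE|$ on $E_y$ are directions of good lines. This linear system has a basis defined over $K$.

The basis elements lie in $R_e$ and have order at least $J$ a.e.\ on $Y$. By Lemma \ref{basic}(d), they vanish on $\cL$. Let $\fy$ be the closed point corresponding to $y$. Their terms of degree $J$ at $\fy$ are binary forms over $K(\fy)$. At a.e.\ $z\in A_\fy$, these forms specialise to forms that vanish in the three directions of $\cL$ at $z$.

If $y$ had at most two good lines, the ideal generated by these forms would contain a power of a nonzero quadratic form. This is impossible, since nonzero elements of $K(\fy)$ are nonzero a.e.\ on $A_\fy$, and $A_\fy$ has positive density.
\end{proof}

\subsection{Step 4: A monodromy argument}

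The point $o$ is generic, so the Lefschetz principle allows us to work over $\mathbb C$. The following lemma contradicts \eqref{third} and Lemma \ref{good}, and thereby proves Proposition \ref{none}.

\begin{lemma}
Let $\Sigma\to\mathbb P^2_{\mathbb C}$ be a finite map of degree $n$ from an irreducible normal surface. Suppose that the fibre over a general point $o$ is partitioned into nonempty sets $Y_0,Z_0$, and that every point of $Y_0$ has at least three good lines. Then $|Z_0|<n/3$.
\end{lemma}

\begin{proof}
Let $\mathcal B$ be the branch curve and let $\mathcal G$ be the monodromy group. For a line $\ell$ through $o$, let $\mathcal G_\ell$ be the image of $\pi_1(\ell\setminus\mathcal B,o)$. Its orbits correspond to the components above $\ell$. By Zariski's theorem, $\mathcal G_\ell=\mathcal G$ if $\ell$ is transverse to $\mathcal B$. So the lines with reducible preimage lie in a proper closed subset $\mathcal X$ of the dual plane. Over a dense Zariski open set of base points, the lines of $\mathcal X$ through the base point and their groups can be transported along paths.

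Let $\mathcal B'$ be a component of $\mathcal B$ that is not a line. Transport the configuration to a point $o'$ very close to a general point $b\in\mathcal B'$, and let $\tau$ be the local monodromy there. At most two lines of $\mathcal X$ through $o'$ are close to the tangent at $b$. Indeed, that tangent belongs to $\mathcal X$ only if the dual curve of $\mathcal B'$ is a component of $\mathcal X$. In that case, by biduality, the pencil at $b$ has contact of order two with $\mathcal X$ there.

Every other line $\ell\in\mathcal X$ through $o'$ crosses $\mathcal B'$ near $b$, so $\tau\in\mathcal G_\ell$. Each $y\in Y_0$ has three good lines, and hence one with $\tau\in\mathcal G_\ell$. Thus $\tau y\in Y_0$. Varying the path shows that $Y_0$ is invariant under the normal subgroup generated by all these local monodromies. Pass to the quotient cover by this subgroup. This preserves the hypothesis and the proportion $|Z_0|/n$.

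We may now assume that $\mathcal B$ is a union of lines. Every good line then joins $o$ to a vertex $x$ of this arrangement. Write $\mathcal G_x$ for its group. The general lines through $x$ form a locally trivial fibration, so $\mathcal G_x$ is normal in $\mathcal G$. The Galois cover with group $\mathcal G/\mathcal G_x$ is pulled back from the pencil at $x$. For another vertex $x'$, the line $ox'$ maps isomorphically to that pencil. Therefore $\mathcal G_x\mathcal G_{x'}=\mathcal G$.

Let $B_x$ be the union of the $\mathcal G_x$-orbits that miss $Z_0$, and put $\beta_x=|B_x|/n$. Averaging over $\mathcal G_x$ and then over $\mathcal G_{x'}$ is averaging over $\mathcal G$. So the sets $B_x$ are pairwise independent for the uniform measure on the fibre.

The function $\sum_x\mathbf 1_{B_x}$ has mean $\beta=\sum\beta_x$ and variance $\sum\beta_x(1-\beta_x)<\beta$. It vanishes on $Z_0$ and is at least $3$ on $Y_0$. Put $\theta=|Y_0|/n$. Then $\beta\ge3\theta$, and by Cauchy--Schwarz the variance is at least $\beta^2(1-\theta)/\theta\ge3\beta(1-\theta)$. Hence $1-\theta<1/3$.
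\end{proof}

\section{The upper bound in fixed characteristic}\label{sec:fixed}

From now on $p$ is fixed. The $p$th power of an element of degree $o(q)$ still has degree $o(q)$, and this will produce new elements of $M$.

\subsection{Three lemmas}

Parametrise an $\F_q$-line as $z_0+te$, and put $T=t^q-t$. On this line, $(U,V)=Te$ and $\cF=T\,d/dt$. A prime denotes $d/dt$.

On $L\in\cL$ we have $(\partial_2G,-\partial_1G)=h_Le$. The polynomial $h_L$ has degree at least $|\cL|-3$, and its roots are rational, of multiplicity at most two. So $f_L=T^2/h_L$ is a polynomial of degree $o(q)$. For $g\in M$, define
\[ \hat g=f_L\,g/T\quad\text{on }L . \]
This function has degree $o(q)$ on all but $o(q)$ lines, and we ignore the exceptional lines. By Lemma \ref{basic}(d), $\hat g$ determines $g$.

\begin{lemma}\label{segre}
Let $g\in M$.
\begin{enumerate}[label=(\alph*)]
\item At a.e.\ $z\in Y$, the three values of $\hat g$ add up to zero.
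\item There is $g^*\in M$ with $\widehat{g^*}=\hat g^{\,p}$.
\item If $p\ne3$, then $\cF g^*+(1-3w)g^*\in KG$.
\end{enumerate}
\end{lemma}

\begin{proof}
Near $z\in Y$ write $G=\gamma L_1L_2L_3$, scaling the lines so that $L_1+L_2+L_3=0$. Use the directions $e_i=(\partial_2L_i,-\partial_1L_i)$, whose sum is zero. Then $f_{L_i}(z)=-1/(\gamma(z)\det(e_1,e_2)^2)$ for each $i$. So the vectors $\xi_i=f_{L_i}(z)e_i$ add up to zero. Since $\hat g(z)=-dg(\xi_i)$ on $L_i$, part (a) follows.

For (b), scale $g$ by an element of $K$ so that it is a polynomial vanishing at every point with $X>0$. The polynomials $g\,\hat g^{\,p-1}$ on the lines $L$ have degree at most $q+o(q)$, and they vanish at all affine intersection points. At a triple point, their derivatives along the $\xi_i$ are $-\hat g(z)^p$, which add up to zero. These are precisely the conditions for them to define a function on the curve $G=0$. Homogenise them to a degree exceeding all their degrees by two, so that they also glue at infinity. Every section of $\cO(d)$ on a plane curve extends to the plane, and such an extension is the required $g^*$.

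On $L$ we have $\cF G/G=-1+Th_L'/h_L$, so $3w=-Tf_L'/f_L$. Therefore $\cF g^*+(1-3w)g^*$ restricts to $T^2(\hat g^{\,p})'/f_L=0$. It lies in $R_2$, so Lemma \ref{basic}(d) gives (c).
\end{proof}

Put $g_1=U^*$ and $g_2=V^*$. These are independent over $K$, since the vectors $(\hat U,\hat V)$ have three distinct directions at a point of $Y$.

\begin{lemma}\label{quad}
Let $p$ be odd, and let $g\in M$ be nonzero on a set of positive density. Let $\beta_1,\beta_2\in K[U,V]$ be forms of degrees $1$ and $2$, possibly zero. Then $g^2+\beta_1g+\beta_2$ does not vanish on $\cL$.
\end{lemma}

\begin{proof}
Otherwise, completing the square, we may assume that $g^2-\beta=\rho G$, with $\beta$ a quadratic form and $\rho\in K$. Here $\rho\ne0$, as we see by evaluating where $g\ne0$. So $g^2-\beta$ has order exactly $3$ a.e.\ on $Y$. In particular $\beta\ne0$, and its quadratic term at such a point is $(dg)^2$.

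Thus $\beta=k\,\alpha(U,V)^2$ with $k\in K$ and $\alpha$ linear over $K$. The cubic term of $g^2-\beta$ at a.e.\ $z\in Y$ is then divisible by $\alpha$. So exactly one line through $z$ has its direction in the kernel of $\alpha$. The lines along which $\alpha(e)$ vanishes identically contradict Observation \ref{obs}(b).
\end{proof}

Let $\nu$ be a fixed power of $p$. For $f\in\cK$, put $\Phi f=f(u+\tau U,v+\tau V)$, expanded in $\cK[\tau]/(\tau^\nu)$.

\begin{lemma}\label{twist}
Suppose that $0\ne H\in R$ and $\Phi H=(1-\tau)^j\,b(\tau U,\tau V)H$, where $b$ is a polynomial over $K$ with constant term $1$. Then $\Phi(H/k)=(1-\tau)^jH/k$ for some $k\in K^\times$.
\end{lemma}

\begin{proof}
On the line $(u,v)=(t,a_1t+a_2)$, put $c(t,\epsilon)=b(\epsilon,a_1\epsilon)$. For almost all $(a_1,a_2)\in\F_q^2$, the function $E=H/T^j$ satisfies $E(t+\epsilon)=c(t,\epsilon)E(t)$ modulo $\epsilon^\nu$. Hence
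\[ c(t,\epsilon+\epsilon_1)=c(t,\epsilon)\,c(t+\epsilon,\epsilon_1)\pmod{\epsilon^\nu,\epsilon_1^\nu}. \]
This identity has degree $o(q)$, so it also holds for indeterminates $a_1,a_2$. Put $\Bbbk=\F_q(a_1,a_2)$. By Hilbert's Theorem 90 for the $\alpha_\nu$-torsor $\Bbbk(t)/\Bbbk(t^\nu)$, we have $c=E(t+\epsilon)/E(t)$ for some $E\in\Bbbk(t)$.

Away from the denominators of $b$, all orders of $E$ are divisible by $\nu$. Each irreducible factor $\pi$ of these denominators stays irreducible and separable on the generic line. Let $n_\pi\in[0,\nu)$ be the order of $E$ along $\pi$, reduced modulo $\nu$, and put $k=\prod\pi^{n_\pi}\in K$. Then $E/k\in\Bbbk(t^\nu)$. So $c=k(t+\epsilon)/k(t)$, which says that $b(\tau U,\tau V)=\Phi k/k$.
\end{proof}

\subsection{The case $p\ge5$}

By Lemma \ref{segre}(c), $\cF g_a+(1-3w)g_a=\rho_aG$ with $\rho_a\in K$. At a point of $Z$, equation \eqref{wdef} gives $dG=-3G\,dw$. Comparing constant and linear terms, we find that a.e.\ on $Z$,
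\begin{equation}\label{jets}
-2g_a=\rho_aG,\qquad 3\,dg_a=-9g_a\,dw-G\,d\rho_a .
\end{equation}
If $\rho_a=0$, then $g_a$ vanishes a.e., so it lies in $KU+KV$. As its differential also vanishes on $Z$, we get $g_a=0$, which is false. So $\rho_a\ne0$.

The nonzero element $\rho_2g_1-\rho_1g_2$ vanishes a.e., so it equals $\beta_1U+\beta_2V$ with $\beta_a\in K$. Taking its differential on $Z$ and using \eqref{jets}, we get
\[ -\beta_1\,du-\beta_2\,dv=\tfrac16G\,(\rho_2\,d\rho_1-\rho_1\,d\rho_2). \]
Thus $G$ agrees a.e.\ on $Z$ with an element of $K^\times$. It follows that $g_1\in kw+KU+KV$ for some $k\in K^\times$. Substituting into \eqref{jets} shows that $4k\,\partial_aw$ agrees a.e.\ on $Z$ with an element of $K$.

By the definition of $\nabla_a$, we have $\nabla_aw=2\partial_aw$ a.e.\ on $Z$. Hence $\nabla_aw\in Kw+KU+KV$. By \eqref{conn}, $\rho_1G=\cF g_1+(1-3w)g_1$ is now a quadratic form in $w,U,V$ over $K$, in which $w^2$ has coefficient $-2k$. This contradicts Lemma \ref{quad}.

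\subsection{The case $p=2$}

Evaluating Lemma \ref{segre}(c) on $Z$ gives $\cF g_a=(1+w)g_a$. Also $\cF G=(1+w)G$. The element $V^2g_1+U^2g_2$ vanishes on $\cL$, and it is nonzero by Lemma \ref{basic}(c). So
\[ \psi=(V^2g_1+U^2g_2)/G\in R_1,\qquad\psi\ne0,\qquad\cF\psi=0. \]
The last equation gives $\partial_1\psi=kV$ and $\partial_2\psi=kU$ with $k\in K$. Then $\partial_1\partial_2\psi=k$ a.e., while the definition of $\psi$ shows that $\partial_1\partial_2\psi$ vanishes a.e.\ on $Z$. Hence $k=0$ and $\psi$ is a square. Its square root lies in $R_{1/2}$ and vanishes a.e.\ on $Z$. Therefore $\sigma\le1/2$.

If $\omega(\phi,\phi')\ne0$, then it lies in $K$. By \eqref{omega}, any common factor of $\phi$ and $\phi'$ then has degree $o(q)$. B\'ezout's theorem would bound the density of $Z$ by $1/4$. So $\omega=0$, and $N=K\phi$ for some $\phi$ by Lemma \ref{line}.

Take $\nu=64$, and put $c=(1-\tau)^{-1}(\Phi G/G)^{1/3}$, choosing the root with constant term $1$. The coefficient of $\tau^i$ in $c\,\Phi\phi$ lies in $R_{\sigma+i}$.

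Near $z\in\F_q^2$, the map $\Phi$ is dilation by $1-\tau$, up to terms of order $q$. Write $G$ as $\gamma$ times a product of lines through $z$, with $\gamma(z)=1$. Let $\phi_j$ be the homogeneous parts of the power series $\gamma^{1/3}\phi$. Up to terms of order $q$,
\[ c\,\Phi\phi=\gamma^{-1/3}\sum_j(1-\tau)^{j-1+X(z)/3}\phi_j. \]
So the coefficient of $\tau^i$ has order at least $i$ a.e.\ on $Y$. It has order at least $i+1$ a.e.\ on $Z$, where $\phi_0=0$. By Lemma \ref{basic}(b), it is a form of degree $i$ in $U,V$ with coefficients in $N=K\phi$.

Consequently $G\phi^3$ satisfies the hypothesis of Lemma \ref{twist} with $j=3$. Apply that lemma and clear denominators with a $\nu$th power. We obtain a polynomial $H\in K^\times G\phi^3$, of degree at most $4q$, with $\Phi H=(1-\tau)^3H$.

At every point of $\F_q^2$, the Taylor terms of $H$ of degree less than $q$ have degree congruent to $3$ modulo $64$. So each Hasse derivative of $H$ of order between $4$ and $62$ vanishes to order at least $5$ everywhere. It is zero by Lemma \ref{basic}(a).

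The four Hasse derivatives of order $3$ are therefore $64$th powers, of polynomials of degree at most $q/16$. Thus the discriminant of the cubic Taylor term of $H$ is the $64$th power of a polynomial of degree at most $q/4$. This discriminant vanishes a.e.\ on $Z$, where the cubic term is a multiple of $(d\phi)^3$. Since $1/3>1/4$, it is identically zero. But it is nonzero at a.e.\ point of $Y$ with $\phi\ne0$, and these points have density at least $2/3-1/2$. This is a contradiction.

\subsection{The case $p=3$}

Here $w$ is not available. Instead, $\cF G/G$ vanishes a.e., so it is a linear form in $U,V$ over $K$. For $\nu=3$ we have $\Phi=1+\tau\cF+\frac12\tau^2(\cF^2+\cF)$, so Lemma \ref{twist} applies with $j=0$. We get $G_1=G/k$ with $\cF G_1=0$. Hence
\[ dG_1=g_0\,(U\,dv-V\,du)\quad\text{for some }g_0\in M. \]
Equality of mixed derivatives gives $\cF g_0=-g_0$. Restricting to a line of $\cL$ gives $\hat g_0=1/k$. Thus Lemma \ref{segre}(a) and (b) hold with $g/g_0$ in place of $\hat g$.

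\smallskip\noindent\textbf{Step 1: The equation $\cF g=-g$.}
Let $K'\subset K$ be the subfield of cubes, which is the kernel of $d$. The elements $1,u,v$ are independent over $K'$. Put
\[ \bz=(1,u,v),\qquad\by=(1,u^q,v^q),\qquad[\ba,\bb]=\det(\ba,\by,\bb),\qquad g_\ba=[\bz,\ba]. \]
A solution $g\in R_1$ of $\cF g=-g$ vanishes a.e., so $g=\alpha_1U+\alpha_2V$ with $\alpha_a\in K$. The equation becomes $\partial_1\alpha_1=\partial_2\alpha_2=\partial_2\alpha_1+\partial_1\alpha_2=0$. Its solutions are exactly the $g_\ba$ with $\ba$ a vector over $K'$. In particular, $g_0=g_{\bb_0}$ for some such vector $\bb_0$.

For any $\bb$ over $K'$, the Pl\"ucker relation gives $g_0\,dg_\bb-g_\bb\,dg_0=[\bb_0,\bb]\,(U\,dv-V\,du)$. So $g_0^2g_\bb-[\bb_0,\bb]G_1$ has zero differential. We may therefore write
\begin{equation}\label{cube}
g_0^2g_\bb-[\bb_0,\bb]G_1=A_\bb^3,\qquad A_\bb\in M.
\end{equation}
At a point of $\F_q^2$ we have $[\bb_0,\bb]=\det(\bb_0,\bz,\bb)$. This is a nonzero element of $K$ unless $\bb$ is proportional to $\bb_0$.

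\smallskip\noindent\textbf{Step 2: A relation in $M$.}
Fix $\ba$ over $K'$, not proportional to $\bb_0$. Let $x=g_\ba/g_0$ on the lines of $\cL$. At a point $z$, the value of $x$ is a projective coordinate of the direction of the line. So at a.e.\ $z\in Y$, its three values are distinct and have sum zero.

Choose $g^{(1)},g^{(2)}\in M$ with $g^{(i)}/g_0=x^{3^i}$ on $\cL$. These quotients have zero derivative along the lines, so $(\cF+1)g^{(i)}=\rho_iG_1$ with $\rho_i\in K$. Since $\cF^3=\cF$, we get $(\cF^2-\cF)\rho_i=0$. The part of this equation that is linear in $U,V$ gives $\rho_i\in K'$.

Suppose that $\rho_1=0$. Then $g^{(1)}=g_\bb$ for some $\bb$. On $\cL$ we get $g_\ba^3=g_0^2g_\bb=A_\bb^3$, so $A_\bb=g_\ba$. Evaluating \eqref{cube} on $Z$ shows that $\bb$ is proportional to $\bb_0$. Then $x^3$ is the restriction of an element of $K$, contrary to $x$ having three distinct values.

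Hence $\rho_1\ne0$, and $g^{(1)}=\rho_1G_1\ne0$ a.e.\ on $Z$. Write $\rho_2/\rho_1=c^3$. Then $g^{(2)}-c^3g^{(1)}=g_\bb$ for some $\bb$ over $K'$. Taking cube roots on $\cL$ gives
\[ g^{(1)}=A_\bb+c\,g_\ba . \]
As $g^{(1)}$ is nonzero on $Z$, the vectors $\bb$ and $\bb_0$ are not proportional.

\smallskip\noindent\textbf{Step 3: A sextic equation for the directions.}
Write $\bb_0=\bc_0^3$ and $\bb=\bc_1^3$, with powers taken entrywise. Put $\Delta=\det(\bc_0,\by^{1/3},\bc_1)\in R_{1/3}$.

Consider an $\F_q$-line with direction $e$, and put $P=\bz\times(0,e)$. This vector is constant along the line, and $\bz\times\by=TP$. Put $s_i=P^{1/3}\cdot\bc_i$. Since $\cF G_1=0$, we have $G_1=\Gamma^3$ on the line, for some rational function $\Gamma$. By \eqref{cube}, $A_\bb=Ts_0^2s_1-\Delta\Gamma$ there. The equation for $g^{(1)}$ becomes
\begin{equation}\label{ode}
\rho_1\Gamma^3=T^2\mathcal Q-T(\Delta\Gamma)'-\Delta\Gamma,\qquad \mathcal Q=(s_0^2s_1+c\,P\cdot\ba)'.
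\end{equation}
Write $\partial_e$ for the derivative in direction $e$. Then $\mathcal Q^3$ is the value of the following sextic form in $e$, whose coefficients lie in $K$:
\[ \Pi(e)=(P\cdot\bb_0)\Bigl((P\cdot\bb_0)\,P\cdot(\partial_e\bc_1)^3-(P\cdot\bb)\,P\cdot(\partial_e\bc_0)^3\Bigr)+(\partial_ec)^3(P\cdot\ba)^3 . \]
On a line of $\cL$ we have $\Gamma=0$, so $\Pi(e)=0$ along it.

We claim that $\Pi\ne0$. Suppose otherwise. Complete $\bc_0,\bc_1$ to a basis with a vector $\bc_2$, and put $\bb_2=\bc_2^3$. Write $\bz=X_0\bb_0+X_1\bb+X_2\bb_2$, so that $X_0,X_1,X_2$ are independent over $K'$. Parametrise $e=e_0+\xi e_1$ over $K$ so that $P\cdot\bb_0=1$ and $P\cdot\bb=\xi$. Since $P\cdot\bz=0$, we have $P\cdot\bb_2=-(X_0+X_1\xi)/X_2$.

Let $\omega_i(e)$ be the $\bc_2$-coordinate of $\partial_e\bc_i$. Then
\[ \Pi-(P\cdot\bb_2)\bigl(\omega_1(e)^3-\xi\,\omega_0(e)^3\bigr)\in K'[\xi]. \]
Multiply by $X_2$ and take the coefficient of $X_0$. This gives $\omega_1(e)^3=\xi\,\omega_0(e)^3$. Both cubes are polynomials in $\xi^3$, so $\omega_0=\omega_1=0$. It follows that $\partial_a\Delta\in K\Delta$.

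Now \eqref{ode} applies on almost every $\F_q$-line with $\mathcal Q=0$. It says that, up to factors of degree $o(q)$, the restriction of $G$ is $\Delta$ times a polynomial of degree at most $(5/3+o(1))q$. That restriction has $(2-o(1))q$ roots, all rational and of multiplicity at most three. So $\Delta$ has at least $(1/9-o(1))q$ rational roots on almost every line. But $\Delta^3=[\bb_0,\bb]$ is nonzero a.e. This proves the claim.

\smallskip\noindent\textbf{Step 4: At most six directions.}
In the coordinate $x$, the form $\Pi$ is a nonzero polynomial over $K$ of degree at most six. Call three distinct roots in $\overline K$ a \emph{block} if their sum is zero. At a.e.\ $z$, specialisation keeps the roots distinct and creates no new block. So the three values of $x$ at a.e.\ $z\in Y$ form the specialisation of a block.

Two blocks share at most one root. There cannot be four blocks: on six points they would have the form $abc$, $ade$, $fbd$, $fce$, and adding their equations in pairs gives $a=f$. So there is one block, or two blocks, or three blocks forming a triangle.

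Suppose that some Galois-invariant set of roots meets every block exactly once. Take a polynomial over $K$ with precisely these roots. The lines of $\cL$ on which $x$ satisfies it identically contradict Observation \ref{obs}(b). This rules out three configurations:
\begin{itemize}
\item two intersecting blocks, by taking their common root;
\item a triangle, by taking the roots that lie in only one block;
\item a single block with a Galois-fixed root.
\end{itemize}

There remain two disjoint blocks, or one block that is a Galois orbit. In both cases the roots in the blocks are separable, because $\deg\Pi\le6$. Each block is the zero set of a polynomial $x^3+a_1x+a_2$. Multiply the corresponding expressions $g^{(1)}+a_1g_\ba+a_2g_0$, taking a single block twice. The product is Galois-invariant, so it is a quadratic form in $g^{(1)},U,V$ over $K$, monic in $g^{(1)}$. It vanishes on $\cL$, which contradicts Lemma \ref{quad}.

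\begin{proof}[Proof of Theorem \ref{main}]
For the sequence chosen in Section \ref{sec:pre}, the characteristic either tends to infinity or is fixed. Propositions \ref{exists} and \ref{none} exclude the first possibility, and the present section excludes the second.
\end{proof}

\section{Concluding remarks}\label{sec:end}

In the integer grid, the counting bound for sets without four collinear points is attained for large $n$ \cite{G6}. Theorem \ref{main} shows that in $\PG(2,q)$ it is not even asymptotically correct. Our proof yields no value of $\varepsilon$, and an explicit constant would be of interest. The method needs almost all secants to carry exactly three points, so it does not decide whether $m_3(2,q)=(1+o(1))q$.

For fixed $k\ge4$, it is natural to ask whether $m_k(2,q)=(k-1-o(1))q$ can hold along a sequence only when $k$ and $q$ are powers of $2$. The arguments of Section \ref{sec:fixed} are specific to triple points, and the case $p\mid k$ appears to require new ideas.

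\end{document}
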